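\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\taumix}{\tau_{\rm mix}}
\newcommand{\para}[1]{\medskip\noindent{\bf #1}\ \ }

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{Claim}[thm]{Claim}

\begin{document}

\title{Slow Potts Dynamics in $\Z^d$ above the Critical Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Above its critical temperature, the ferromagnetic $q$-state Potts model on $\Z^d$ has a
unique Gibbs state, with exponentially decaying correlations. When $d=2$ or $q=2$ it also has
strong spatial mixing, so its Glauber dynamics in a cube is fast under every boundary
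condition. We show that both conclusions fail for every $d\ge3$ once $q$ is large. There is a
$\beta_*<\beta_c$ such that, at \emph{every} $\beta\in(\beta_*,\beta_c)$, suitable boundary
conditions on cubes of side $n$ make the Glauber and Swendsen--Wang dynamics take
$\exp(\Omega(n^{d-2}))$ steps to mix. For the Glauber dynamics the exponent is optimal up to
a factor $\log n$. The proof creates a first-order transition on one face of the cube. It
combines the random-cluster couplings that Blanca and Sinclair used to prove rapid mixing in
$\Z^2$ with a contour estimate for a hierarchical family of boundary conditions.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite graph. The ferromagnetic {\it Potts model} on $G$, with $q\ge2$
colors and inverse temperature $\beta>0$, gives each coloring $\sigma\in\{1,\dots,q\}^V$ the
probability
\[
\mu(\sigma)=\frac1Z\prod_{uv\in E}e^{\beta\one\{\sigma_u=\sigma_v\}} .
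\]
We take $G$ to be the cube $\Lambda_n=\{1,\dots,n\}^d$. A {\it boundary condition} fixes the
color of every vertex of $\Z^d\setminus\Lambda_n$ adjacent to the cube, and the edges to these
vertices are then included in the product.

\para{Spatial mixing in $\Z^d$.}
The model has a phase transition at a value $\beta_c=\beta_c(q,d)$. Duminil-Copin, Raoufi and
Tassion~\cite{DRT} proved that for all $\beta<\beta_c$ the influence of the boundary on a
vertex decays exponentially in its distance from the boundary. This is {\it weak spatial
mixing}. {\it Strong spatial mixing} asks for more: in every cube and under every boundary
condition, the effect of recoloring one boundary vertex $y$ on the law of the colors in a set
must decay exponentially in the distance of that set from $y$, even if the set touches the
boundary elsewhere.

Strong spatial mixing holds for all $\beta<\beta_c$ when $d=2$~\cite{MOS,BDC} and when
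$q=2$~\cite{DSS}. Whether it does so in the remaining cases has been open. Gheissari and
Sinclair~\cite[Section~1.2]{GS} record the belief that for $q\ge3$ and $d\ge3$ it breaks down
at some temperature strictly above the critical one.

\para{Glauber dynamics.}
The question matters because of its consequences for dynamics. The {\it Glauber dynamics}
repeatedly picks a uniformly random vertex and resamples its color given the others. Its
{\it mixing time} $\taumix$ is the number of steps needed to come within total variation
distance $1/4$ of $\mu$ from the worst start. Strong spatial mixing implies
$\taumix=O(n^d\log n)$ under all boundary conditions~\cite{MO,DSVW}, and it implies an
$O(\log n)$ bound for the non-local {\it Swendsen--Wang dynamics}~\cite{BCPSV}. As far as we
know, no lower bounds of larger order were available for a cube at any $\beta<\beta_c$.

\para{Results.}
We settle the question in every dimension $d\ge3$ for large $q$.

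\begin{thm}\label{thm:main}
Let $d\ge3$ and $q\ge q_0(d)$. There is a $\beta_*<\beta_c(q,d)$ with the following property.
For every $\beta\in(\beta_*,\beta_c)$ there is a $c>0$ such that, for every sufficiently large
power of two $n$, some boundary condition on $\Lambda_{n-1}$ makes the mixing times of both
the Glauber dynamics and the Swendsen--Wang dynamics at least $\exp(cn^{d-2})$.
\end{thm}

\begin{cor}
For $d\ge3$ and $q\ge q_0(d)$, strong spatial mixing fails at every
$\beta\in(\beta_*,\beta_c)$.
\end{cor}

\noindent
The corollary is immediate from the implication in~\cite{MO,DSVW}.

At the endpoint $\beta_*$, a monochromatic face is already enough to destroy spatial mixing.
We state this for the random-cluster model. Blanca and Sinclair~\cite{BS} proved that in
$\Z^2$ this model has spatial mixing throughout the sub-critical regime under
{\it side-homogeneous} boundary conditions, in which some sides are wired together and the
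rest are free. The next theorem shows that their result does not extend to $d\ge3$, as was
also expected in~\cite{GS}.

\begin{thm}\label{thm:side}
Let $d\ge3$, $q\ge q_0(d)$ and $\beta=\beta_*$. Consider the random-cluster model in any box
whose bottom side is wired, and any edge joining that side to the box. Changing the other
sides from free to wired raises the probability that this edge is open by at least $1/3$.
\end{thm}

Finally, the exponent in Theorem~\ref{thm:main} cannot be improved by more than a logarithm.
This follows from a routine block argument, for which we claim no novelty.

\begin{thm}\label{thm:upper}
For $d\ge3$, $q\ge2$ and $\beta<\beta_c$, the Glauber dynamics on $\Lambda_n$ has mixing time
$\exp(O(n^{d-2}\log n))$ under every boundary condition.
\end{thm}

Our starting point is the key idea of~\cite{BS}. When a boundary condition has a single wired
class, a monotone coupling confines all disagreements to the cluster of that class, and
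outside this cluster the measure is free. In~\cite{BS} this shows that a wired side transmits
no influence. We use the same couplings to analyze one face of the cube, called the
{\it floor}, and to separate it from the other faces. The argument has three steps.

First, we show that slightly below $\beta_c$ a floor of color~1 is {\it wet}: most vertices
next to it have color~1. Recoloring a sparse set of floor vertices makes it {\it dry}.
Second, we pass from the wet floor to the dry one through a nested family of patterns. These
patterns have no common small period, yet we prove that under each of them an interface
between wet and dry regions has a cost proportional to its size. Some pattern in the family
therefore makes the dry state metastable. This step is what gives a whole interval of
temperatures. Third, the first two steps are carried out with periodic sides, and the
coupling of~\cite{BS} lets us replace these by fixed colors.

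Our results leave open the case of small $q\ge3$. The proof needs a strongly discontinuous
transition at $\beta_c$, and for $q=d=3$ even discontinuity is, to our knowledge, unproved.

Section~\ref{sec:prelim} collects the facts we use. Section~\ref{sec:contours} proves the
contour estimates, and Section~\ref{sec:wet} produces the wet and dry floors.
Theorems~\ref{thm:main}, \ref{thm:side} and~\ref{thm:upper} are proved in
Sections~\ref{sec:lower}, \ref{sec:side} and~\ref{sec:upper}, respectively.

\para{Related work.}
Weak spatial mixing is known not to imply strong spatial mixing for general spin systems.
Examples include the Czech models~\cite{Shl} and the layering transitions of Ising and
solid-on-solid systems in a field~\cite{Bas,CM}. For the Potts model with large $q$, van
Enter, Fern\'andez and Koteck\'y~\cite{EFK} found transitions above the critical temperature
when spins are fixed throughout the bulk, and Dobrovolny, Laanait and Ruiz~\cite{DLR} found
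surface transitions when the coupling to the wall differs from that in the bulk. Neither
setting is a cube with a boundary condition. For the random-cluster model, wirings that no
planar configuration can induce give exponential mixing times already in $\Z^2$~\cite{BGV}.

Positive results for $\beta<\beta_c$ and $d\ge3$ avoid arbitrary boundary conditions. The
random-cluster dynamics mixes in optimal time on tori and on free boxes~\cite{GS}, and Yin and
Khemani~\cite{YK} recently obtained a spectral gap for the Glauber dynamics of the Potts Gibbs
state at all $\beta<\beta_c$. Theorem~\ref{thm:main} shows that bounds of this kind cannot be
uniform in the boundary condition.

Several other ideas are borrowed. Excluding intermediate densities by chessboard estimates
follows Koteck\'y and Shlosman~\cite{KS}. Positive correlation properties of the vertices of
one color were studied by H\"aggstr\"om~\cite{Hag}. Detecting wetting by differentiating in
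the coupling to the wall goes back to Fr\"ohlich and Pfister~\cite{FP}. The effect of a field
of order $1/n$ on a box in the coexistence regime was analyzed by Schonmann and
Shlosman~\cite{SS}.

\section{Preliminaries}\label{sec:prelim}

We refer to~\cite{Gri,LPW} for background. Throughout, $w=e^\beta-1$ and $p=1-e^{-\beta}$.

\para{The random-cluster representation.}
The random-cluster measure gives a set $\omega\subseteq E$ of {\it open} edges the weight
$w^{|\omega|}q^{k(\omega)}$, where $k(\omega)$ counts clusters. These weights sum to $Z$. In
the Edwards--Sokal coupling, each monochromatic edge of $\sigma$ is open independently with
probability $p$, and given $\omega$ the clusters receive independent uniform colors. Vertices
fixed to a common color are {\it wired}, i.e., identified, and their cluster keeps that color.
A Swendsen--Wang step samples $\omega$ given $\sigma$ and then a new $\sigma$ given $\omega$;
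this chain is reversible.

For $q\ge1$ the measure satisfies the FKG inequality. It increases stochastically when edges
are added, edge weights are raised, or vertices are wired. We refer to this as
{\it monotonicity}. Let $h(\beta)$ be the probability that a given edge is open in the wired
measure on $\Z^d$.

\begin{fact}[\cite{DRT}]\label{fact:decay}
For $\beta<\beta_c$ there is a $c>0$ such that, in the wired ball of radius $r$ in $\Z^d$, the
center is connected to the boundary with probability at most $e^{-cr}$.
\end{fact}

\begin{fact}[\cite{KS,LMMRS}; see {\cite[Section~7.5]{Gri}}]\label{fact:largeq}
Fix $d$. As $q\to\infty$ we have $\beta_c\to\infty$, $h(\beta_c)\to1$ and
$\sup_{\beta<\beta_c}h(\beta)\to0$.
\end{fact}

\para{Confining disagreements.}
The following is the Potts version of the coupling in~\cite[Section~4]{BS}, which in turn
builds on Alexander~\cite{Ale}.

\begin{lem}\label{lem:coupling}
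Let $\xi,\xi'$ be colorings of $F\subseteq V$. One can couple
$\sigma\sim\mu(\cdot\mid\xi)$, $\sigma'\sim\mu(\cdot\mid\xi')$ and a random-cluster
configuration $\omega$ with $F$ wired so that $\sigma=\sigma'$ outside the cluster $W$ of $F$
in $\omega$.
\end{lem}

\begin{proof}
The edge configuration $\omega_\xi$ that accompanies $\sigma$ has the law of $\omega$
conditioned on a decreasing event: no open path joins two vertices of $F$ of different colors.
The same holds for $\omega_{\xi'}$. Reveal the edges one at a time, always choosing an edge
that touches the part of $W$ found so far, and use one uniform variable to decide its state in
all three configurations. By FKG and monotonicity, every revealed edge that is open in
$\omega_\xi$ or $\omega_{\xi'}$ is open in $\omega$. At the end, all edges leaving $W$ are
closed in all three. Both Potts measures are then free on $V\setminus W$, and we use the same
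sample there.
\end{proof}

\para{Cylinders and floors.}
Let $n$ be a power of two and $N=n^{d-1}$. The {\it cylinder} is the graph
$(\Z/n\Z)^{d-1}\times\{1,\dots,n\}$. Its $j$-th {\it layer} consists of the $N$ vertices of
height $j$. A {\it floor} is a map $\tau:(\Z/n\Z)^{d-1}\to\{1,2\}$. We join $(x,1)$ by a
{\it floor edge} to a vertex $(x,0)$ of fixed color $\tau_x$, and leave the top free. Write
$\mu^\tau$ and $Z^\tau$ for the measure and the partition function. The all-ones floor is
$\one$, and $\emptyset$ means that there are no floor edges. Changing $\tau$ at one site
changes any probability by a factor of at most $e^{2\beta}$.

The {\it density} of a set of vertices is the fraction of them that have color~1. A
{\it plaquette} is a unit $(d-1)$-dimensional cube in a layer. It is {\it mixed} if it has a
vertex of color~1 and a vertex of another color. A set of plaquettes is mixed if all its
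members are. Two plaquettes are adjacent if they share a vertex.

\para{Chessboard estimates.}
Let $\ell\le n/2$ be a power of two. An {\it $\ell$-cell} is a box $\ell z+[0,\ell]^{d-1}$ in
$(\Z/n\Z)^{d-1}$. The reflections in the hyperplanes $\{x_i=a\ell\}$, $a\in\Z$, generate a
group $\Gamma_\ell$ of order $(n/\ell)^{d-1}$, which acts simply transitively on the
$\ell$-cells. If $\tau$ is $\Gamma_\ell$-invariant, then the Markov property makes $\mu^\tau$
reflection positive for these reflections. For an event $\mathcal E$ that depends on the
colors above one $\ell$-cell, let
\[
\zz_\ell(\mathcal E)=\mu^\tau\Big(\bigcap_{g\in\Gamma_\ell}g\mathcal E\Big)^{1/|\Gamma_\ell|}.
\]

\begin{fact}[\cite{FILS}; see {\cite[Section~5]{Bis}}]\label{fact:chess}
Let $\tau$ be $\Gamma_\ell$-invariant. If $\mathcal E_1,\dots,\mathcal E_k$ belong to distinct
cells, then $\mu^\tau(\bigcap_i\mathcal E_i)\le\prod_i\zz_\ell(\mathcal E_i)$. If they belong
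to the same cell, then $\zz_\ell(\bigcup_i\mathcal E_i)\le\sum_i\zz_\ell(\mathcal E_i)$.
\end{fact}

\para{Log-supermodularity.}
A function $f\ge0$ on the subsets of a finite set is {\it log-supermodular} if
$f(S)f(S')\le f(S\cup S')f(S\cap S')$ for all $S,S'$.

\begin{fact}[\cite{AD}]\label{fact:AD}
If non-negative functions satisfy $f_1(S)f_2(S')\le f_3(S\cup S')f_4(S\cap S')$ for all
$S,S'$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. In particular, summing a log-supermodular
function over some of its coordinates gives a log-supermodular function.
\end{fact}

\para{Bottlenecks.}
For a Markov chain $P$ with stationary law $\pi$, let
$Q(A,B)=\sum_{\sigma\in A}\pi(\sigma)P(\sigma,B)$. If $\pi(A)\le1/2$,
then~\cite[Chapter~7]{LPW}
\begin{equation}\label{eq:conductance}
\taumix\ge\frac{\pi(A)}{4\,Q(A,A^c)} .
\end{equation}

\para{Constants.}
From now on $d\ge3$. We will choose, in this order, an integer $i_0$, a large number $\beta_0$
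and the threshold $q_0$, all depending only on $d$. The value of $\beta_0$ is raised finitely
many times. We set $b=2^{-d}\beta$.

\section{Contour estimates}\label{sec:contours}

In this section we show that a layer is unlikely to have an intermediate density. The
estimates hold for all $q\ge2$ and $\beta\ge\beta_0$. We begin with the homogeneous floor.

\begin{lem}\label{lem:peierls}
For every set $D$ of plaquettes in one layer, $\mu^\one(D\text{ is mixed})\le e^{-b|D|}$.
\end{lem}

\begin{proof}
Let $V$ be the vertex set of the cylinder and $L_1$ its first layer. The set $S$ of vertices
of color~1 has the law
\[
\pi(S)\propto e^{\beta|E(S)|+\beta|S\cap L_1|}\,Y(V\setminus S),
\]
where $E(S)$ is the set of edges inside $S$, and $Y(T)$ is the partition function with $q-1$
colors on the graph induced by $T$. We have
\[
Y(T)=\sum_\omega\one\{\omega\subseteq E(T)\}\,w^{|\omega|}(q-1)^{k(\omega)-|V\setminus T|},
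\]
where $k(\omega)$ counts the clusters of $(V,\omega)$. The summand is log-supermodular in the
pair $(T,\omega)$, so $Y$ is log-supermodular by Fact~\ref{fact:AD}. If $m(S,S')$ is the
number of edges between $S\setminus S'$ and $S'\setminus S$, then
$|E(S\cup S')|+|E(S\cap S')|=|E(S)|+|E(S')|+m(S,S')$. Hence
\begin{equation}\label{eq:strict}
\pi(S)\pi(S')\le e^{-\beta m(S,S')}\,\pi(S\cup S')\,\pi(S\cap S').
\end{equation}

Fix a non-constant pattern $\xi$ for the indicator of $S$ on one plaquette. Its images under
$\Gamma_1$ form a $2$-periodic pattern on the whole layer. In some direction $i$, at least
$N/2^{d-2}$ edges of this pattern have unequal endpoints. Shifting the pattern by one step in
direction $i$ exchanges the two endpoint values on each of these edges, and does not change
its probability. By~\eqref{eq:strict} and Fact~\ref{fact:AD}, the square of this probability
is at most $\exp(-\beta N/2^{d-2})$. Thus $\zz_1(\xi)\le\exp(-\beta/2^{d-1})$. There are fewer
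than $2^{2^{d-1}}$ patterns, so $\zz_1(\text{mixed})\le e^{-b}$ if $\beta_0$ is large. Now
apply Fact~\ref{fact:chess}.
\end{proof}

The proof used translation invariance. We next allow floors that lose this symmetry gradually,
at a bounded number of sites per cell on each dyadic scale.

Let $j\ge i_0$ and $2^j\le n/2$. A floor $\tau$ is {\it $j$-graded} if there are floors
$\tau_{i_0-1}=\one,\tau_{i_0},\dots,\tau_j=\tau$ such that, for $i_0\le i\le j$, the floor
$\tau_i$ is $\Gamma_{2^i}$-invariant and differs from $\tau_{i-1}$ in at most
$2^{d-1}|\Gamma_{2^i}|$ sites. Let $N_i(D)$ be the number of $2^i$-cells that contain a
plaquette of $D$.

\begin{lem}\label{lem:graded}
If $\tau$ is $j$-graded, then for every set $D$ of plaquettes in one layer,
\[
\mu^\tau(D\text{ is mixed})\le\exp\Big(-b|D|+2^d\beta\sum_{i=i_0}^jN_i(D)\Big).
\]
\end{lem}

\begin{proof}
We use induction on $j$. For $j=i_0-1$ the statement is Lemma~\ref{lem:peierls}. For
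$j\ge i_0$, let $\Gamma=\Gamma_{2^j}$, and let $D_R$ be the part of $D$ in the $2^j$-cell $R$.
We apply Fact~\ref{fact:chess} and then replace $\tau_j$ by $\tau_{j-1}$, which costs a factor
of at most $\exp(2^d\beta|\Gamma|)$. This gives
\[
\mu^{\tau_j}(D\text{ is mixed})
\le\prod_{R:\,D_R\ne\emptyset}\mu^{\tau_j}(\Gamma D_R\text{ is mixed})^{1/|\Gamma|}
\le\prod_{R:\,D_R\ne\emptyset}e^{2^d\beta}\,
\mu^{\tau_{j-1}}(\Gamma D_R\text{ is mixed})^{1/|\Gamma|}.
\]
The product has $N_j(D)$ factors. Since $|\Gamma D_R|=|\Gamma||D_R|$ and
$N_i(\Gamma D_R)=|\Gamma|N_i(D_R)$ for $i<j$, the induction hypothesis completes the proof.
\end{proof}

Lemma~\ref{lem:graded} is useful only for sets that meet few large cells. The next lemma shows
that an intermediate density always produces such a set.

\begin{lem}\label{lem:witness}
For $\delta\in(0,1/2)$ there are $c_1,C_1>0$, depending only on $d$ and $\delta$, with the
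following property. For each $\ell\ge1$ there is a family $\mathcal W$ of sets of plaquettes
in $[0,\ell]^{d-1}$ such that:
\begin{enumerate}[(a)]
\item if the density of $[0,\ell]^{d-1}$ lies in $(\delta,1-\delta)$, then some
$D\in\mathcal W$ is mixed;
\item every $D\in\mathcal W$ has $|D|\ge c_1\ell^{d-2}$, and at most $e^{C_1T}$ members of
$\mathcal W$ have size $T$;
\item if $\ell$ is a power of two and $2^i\le\ell$, then $N_i(D)\le C_12^{-i/3}|D|$ for all
$D\in\mathcal W$.
\end{enumerate}
\end{lem}

\begin{proof}
Here $c$ and $C$ denote positive constants depending on $d$ and $\delta$. Let $v=\ell^{d-1}$
and $\kappa=(d-1)/(d-2)\le2$. We let $\mathcal W$ consist of the sets whose size $T$ and number
of connected components $M$ satisfy
\begin{equation}\label{eq:witness}
T\ge c_1\ell^{d-2},\qquad M^2v\le CT^3 .
\end{equation}

(a) Call an edge {\it cut} if exactly one of its endpoints has color~1. For a component
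$\gamma$ of the mixed plaquettes in the box, let $F_\gamma$ be the set of cut edges in its
plaquettes. The sets $F_\gamma$ partition the cut edges. Every unit square lies in a plaquette,
so its cut edges, which are even in number, all belong to one $F_\gamma$. Unit squares generate
the cycle space of the box. Hence $F_\gamma$ is the edge boundary of a vertex set $U_\gamma$,
which we take to contain at most half of the box. The isoperimetric inequality in the
box~\cite{BL} gives $|U_\gamma|\le C|\gamma|^\kappa$. The symmetric difference of all the
$U_\gamma$ is the set of vertices of color~1 or its complement, because it has the same edge
boundary. Therefore
\[
\sum_\gamma|\gamma|^\kappa\ge cv .
\]

If some $|\gamma|\ge\ell^{d-2}$, then $D=\gamma$ satisfies~\eqref{eq:witness}. Otherwise, for
$2^a<\ell^{d-2}$, let $M_a$ be the number of components with size in $[2^a,2^{a+1})$. The
numbers $\lambda_a=2^{-a}+(2^a/\ell^{d-2})^{\kappa-1}$ have a bounded sum, so
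$M_a2^{a\kappa}\ge cv\lambda_a$ for some $a$. The first term of $\lambda_a$ gives
$v\le C8^aM_a$. The second gives $M_a2^a\ge c\ell^{d-2}$, since $(d-2)(\kappa-1)=1$. The union
of these $M_a$ components satisfies~\eqref{eq:witness}.

(b) Choose one plaquette from each component, and then the rest of the set. The number of sets
with given $T$ and $M$ is at most $\binom vMC^T$. By~\eqref{eq:witness},
$\log\binom vM\le M+3M^{2/3}v^{1/3}\le CT$. Sum over $M\le T$.

(c) A connected set of $m$ plaquettes meets at most $C(m2^{-i}+1)$ cells of side $2^i$, and
there are $v2^{-i(d-1)}$ such cells in all. So
\[
N_i(D)\le CT2^{-i}+\min\{CM,\,v2^{-i}\}\le CT2^{-i}+CM^{2/3}v^{1/3}2^{-i/3}\le C2^{-i/3}T.
\qedhere
\]
\end{proof}

We call an $\ell$-cell {\it low} if its density in layer~1 is at most $1/20$, {\it high} if
this density is at least $19/20$, and {\it intermediate} otherwise.

\begin{lem}\label{lem:gap}
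\begin{enumerate}[(i)]
\item For each $\delta\in(0,1/2)$, if $\beta$ is large in terms of $d$ and $\delta$, then the
$\mu^\one$-probability that some layer has density in $(\delta,1-\delta)$ tends to $0$ as
$n\to\infty$.
\item There are $i_0$, $\beta_0$ and $c_0>0$, depending only on $d$, such that for
$\beta\ge\beta_0$, every $j$-graded floor and $\ell=2^j$,
\[
\zz_\ell(\text{intermediate})\le\exp(-c_0\ell^{d-2}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply Lemma~\ref{lem:witness} with $\ell=n-1$, and Lemma~\ref{lem:peierls}. If
$b\ge C_1+2$, each of the $n$ layers contributes at most
$\sum_{T\ge c_1(n-1)^{d-2}}e^{-2T}$.

For (ii), take $\delta=1/20$ in Lemma~\ref{lem:witness}, and choose $i_0$ so that
$2^dC_1\sum_{i\ge i_0}2^{-i/3}\le2^{-d-1}$. Lemma~\ref{lem:graded}, applied to $\Gamma_\ell D$,
together with (c) gives $\zz_\ell(D\text{ is mixed})\le e^{-b|D|/2}$ for $D\in\mathcal W$. If
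$b/2\ge C_1+2$, then (a), (b) and the subadditivity of $\zz_\ell$ give the bound
$\sum_{T\ge c_1\ell^{d-2}}e^{-2T}\le\exp(-c_1\ell^{d-2})$.
\end{proof}

We now fix $i_0$, large enough that $\ell_0=2^{i_0}$ also satisfies
$\rho:=\ell_0^{-(d-1)}\le1/20$.

\section{Wet and dry floors}\label{sec:wet}

In this section we find two graded floors under which layer~1 behaves in opposite ways.

Let $B$ be a box in the half-space $\Z^{d-1}\times\{1,2,\dots\}$ that rests on the floor. Let
$\nu_B^0$ be the random-cluster measure in which the floor edges of $B$ lead to a single wired
vertex and the other sides are free. Let $\nu_B^1$ be the measure in which all edges leaving
$B$ lead to that vertex. For a fixed floor edge $e$, define
\[
\theta^0(\beta)=\sup_B\nu_B^0(e\text{ is open}),\qquad
\theta^1(\beta)=\inf_B\nu_B^1(e\text{ is open}).
\]
By monotonicity these are limits as $B$ grows, and they are non-decreasing in $\beta$. Also,
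$\theta^0$ is lower semicontinuous and $\theta^1$ is upper semicontinuous.

The first lemma says that a wired floor alone creates at least as much order as wiring at
infinity creates in the bulk.

\begin{lem}\label{lem:wetting}
For all $q>1$ and $\beta>0$ we have $\theta^0(\beta)\ge h(\beta)$.
\end{lem}

\begin{proof}
Let $B_k=\{1,\dots,r\}^{d-1}\times\{1,\dots,k\}$, and give its floor edges a weight
$\lambda\ge w$. Write $\nu^0_{k,\lambda}$ and $\nu^1_{k,\lambda}$ for the two measures, and
$\Delta_k(\lambda)$ for the logarithm of the ratio of the second partition function to the
first. Let $e_x$ be the floor edge below $(x,1)$. Then
\[
\frac{d\Delta_k}{d\log\lambda}
=\sum_x\big(\nu^1_{k,\lambda}(e_x\text{ is open})-\nu^0_{k,\lambda}(e_x\text{ is open})\big)\ge0 .
\]
As $\lambda\to\infty$, layer~1 merges with the floor and its side edges become loops. Hence
\[
\Delta_k(\infty)=\Delta_{k-1}(w)+2(d-1)\beta r^{d-2}.
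\]
Moreover, $\Delta_k(w)$ lies between $0$ and $\beta$ times the number of edges through the
sides and the top. The sum of $\Delta_k(\infty)-\Delta_k(w)$ over $r<k\le2r$ therefore
telescopes, and is at most $4d\beta r^{d-1}$. So there are $k\in(r,2r]$ and $\lambda\in[w,3w]$
with
\begin{equation}\label{eq:agree}
\sum_x\big(\nu^1_{k,\lambda}(e_x\text{ is open})-\nu^0_{k,\lambda}(e_x\text{ is open})\big)
\le4d\beta r^{d-2}.
\end{equation}
Let $f_x$ be the edge from $(x,1)$ to $(x,2)$. We use the following claim, proved below.

\begin{Claim}\label{claim:transfer}
There is a $c=c(d,q,\beta)>0$ such that, for all $x$,
\[
\nu^1_{k,\lambda}(e_x\text{ is open})-\nu^0_{k,\lambda}(e_x\text{ is open})
\ge c\big(\nu^1_{k,\lambda}(f_x\text{ is open})-\nu^0_{k,\lambda}(f_x\text{ is open})\big).
\]
\end{Claim}

\noindent
By monotonicity, $\nu^1_{k,\lambda}(f_x\text{ is open})\ge h(\beta)$. So~\eqref{eq:agree} and
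the claim show that the average over $x$ of $\nu^0_{k,\lambda}(f_x\text{ is open})$ is at least
$h(\beta)-O(1/r)$. Raising $\lambda$ to infinity only increases this average. It also turns the
$f_x$ into the floor edges of a copy of $B_{k-1}$, with the ordinary weight $w$. Each of these
is open with probability at most $\theta^0(\beta)$. Let $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:transfer}]
Run the continuous-time heat-bath dynamics for the two measures under the identity coupling
of~\cite{BS}, which uses the same clocks and the same uniform variables. An update opens an
edge of weight $y$ if its variable is below $y/(1+y)$ when the endpoints are otherwise
connected, and below $y/(q+y)$ when they are not. The coupling is monotone, so it has a
stationary version $X_t\subseteq Y_t$ with marginals $\nu^0_{k,\lambda}$ and
$\nu^1_{k,\lambda}$.

Let $x'$ be a neighbor of $x$ in the base of the box. With probability at least $c$,
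independently of $(X_0,Y_0)$, all of the following happen during the time interval $[0,1]$:
\begin{itemize}
\item $f_x$ is not updated;
\item the horizontal edges at $(x,1)$ are closed in both copies;
\item the path $(x,2),(x',2),(x',1),(x',0)$ is opened in both copies;
\item after the last update of these edges, $e_x$ receives its last update, with a variable
between $\lambda/(q+\lambda)$ and $\lambda/(1+\lambda)$.
\end{itemize}
Suppose also that $f_x\in Y_0\setminus X_0$. At the last update of $e_x$, its endpoints are
otherwise connected in $Y$ but not in $X$. Hence $e_x\in Y_1\setminus X_1$, and stationarity
gives the claim.
\end{proof}

We can now define the threshold in our theorems:
\[
\beta_*=\sup\{\beta:\theta^0(\beta)\le1/2\}.
\]
For large $q$, Lemma~\ref{lem:wetting} and Fact~\ref{fact:largeq} give
$\theta^0(\beta_c)>1/2$. By lower semicontinuity, $\beta_*<\beta_c$ and
$\theta^0(\beta_*)\le1/2$. Given all other colors, a vertex has color~1 with probability at
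most $e^{2d\beta}/q$. So $\beta_*\ge\beta_0$ once $q\ge2e^{2d\beta_0}$.

\begin{lem}\label{lem:wet}
If $\beta>\beta_*$, then
$\mu^\one(\text{layer 1 has density at most }1/2)\le e^{-\Omega(N)}$.
\end{lem}

\begin{proof}
Fix a box $B$ so large that the expected fraction of open floor edges under $\nu_B^0$ exceeds
$1/2$. Place disjoint copies of $B$ on the floor of the cylinder, covering all but $o(N)$ of
its sites. By monotonicity, the random-cluster configuration dominates independent samples from
$\nu^0_B$ in these copies. The upper endpoint of an open floor edge has color~1, so the lemma
follows from Hoeffding's inequality.
\end{proof}

We turn to the dry floor. The next lemma shows that for $\beta<\beta_c$ the system gains very
little from a monochromatic floor, however thick the wet region is. The trivial bound would be
$Z^\one\le e^{\beta N}Z^\emptyset$.

\begin{lem}\label{lem:gain}
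For every $\varepsilon>0$ there are $\beta_0$ and $q_0$, depending on $d$ and $\varepsilon$,
such that for $q\ge q_0$, $\beta_0\le\beta<\beta_c$ and all large $n$,
\[
Z^\one\le e^{\varepsilon\beta N}Z^\emptyset .
\]
\end{lem}

\begin{proof}
Assume $\varepsilon<1$ and let $\delta=\varepsilon/4$. Write $Z_j^\one$ and $Z_j^\emptyset$ for
the partition functions of the cylinder with $j$ layers. Let $Z_j^+$ be the part of $Z_j^\one$
in which the top layer has density at least $1-\delta$. All three equal $1$ for $j=0$.

By Lemma~\ref{lem:gap}(i), with $\mu^\one$-probability at least $1/2$ no layer has density in
$(\delta,1-\delta)$. On this event, let $j\in\{0,\dots,n\}$ be maximal such that layers
$1,\dots,j$ have density at least $1-\delta$. At most $2\delta N$ of the edges between heights
$j$ and $j+1$ are monochromatic. Removing all edges between these heights gives
\begin{equation}\label{eq:cut}
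Z_n^\one\le2e^{2\delta\beta N}\sum_{j=0}^nZ_j^+Z_{n-j}^\emptyset .
\end{equation}

To bound $Z_j^+$, stack $k$ configurations counted by it. The top layer of each one serves as
the floor of the next, and differs from $\one$ in at most $\delta N$ sites. Hence
\[
\big(e^{-\delta\beta N}Z_j^+\big)^k\le Z_{kj}^\one\le e^{\beta N}Z_{kj}^\emptyset .
\]
In the free cylinder with $kj$ layers, $(Z_j^\emptyset)^k/Z_{kj}^\emptyset$ is the probability
that all $(k-1)N$ edges between consecutive blocks of $j$ layers are closed. By comparison with
a wired ball of radius $\lfloor n/3\rfloor$, each edge is open with probability at most
$h(\beta)+o(1)$ as $n\to\infty$, uniformly in $k$ and $j$. This is at most $1/2$ by
Fact~\ref{fact:largeq}. So FKG gives $Z_{kj}^\emptyset\le(2^NZ_j^\emptyset)^k$. Letting
$k\to\infty$, we obtain $Z_j^+\le(2e^{\delta\beta})^NZ_j^\emptyset$.

Since $Z_j^\emptyset Z_{n-j}^\emptyset\le Z_n^\emptyset$, inequality~\eqref{eq:cut} yields
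$Z_n^\one\le2(n+1)(2e^{3\delta\beta})^NZ_n^\emptyset$. This is enough when $\delta\beta\ge1$
and $n$ is large.
\end{proof}

Let $O_0$ be the set of centers of the $\ell_0$-cells. It is a single $\Gamma_{\ell_0}$-orbit,
of size $\rho N$. Let $\tau^*$ be the floor with color~2 on $O_0$ and color~1 elsewhere. This
floor is $j$-graded for every admissible $j$.

\begin{lem}\label{lem:dry}
If $q\ge q_0$ and $\beta_0\le\beta<\beta_c$, then
$\mu^{\tau^*}(\text{layer 1 has density at least }0.9)\le e^{-\Omega(N)}$.
\end{lem}

\begin{proof}
Let $\mathcal H_a$ be the event that layer~1 has density at least $a$. Let $m_1$ and $m_2$
count the vertices $(x,1)$ with $x\in O_0$ that have colors 1 and 2. We use the superscript
$\circ$ for the system with floor $\one$ from which the floor edges at $O_0$ have been removed.
Let $\mathcal F$ be the event that at least $0.8N$ floor edges are open in its Edwards--Sokal
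coupling. Given any $\sigma\in\mathcal H_{0.9}$, at least $0.85N$ floor edges are
monochromatic, so $\mathcal F$ has conditional probability at least $1/2$ if $\beta_0$ is
large. Thus
\begin{equation}\label{eq:dry1}
Z^{\tau^*}\mu^{\tau^*}(\mathcal H_{0.9})=Z^\circ\,\E^\circ[e^{\beta m_2};\mathcal H_{0.9}]
\le2Z^\circ\,\E^\circ[e^{\beta m_2};\mathcal F].
\end{equation}

Condition on the open cluster $W$ of the floor and on its edges; this determines $\mathcal F$.
Outside $W$ the measure is free. Averaging over the colors of the clusters $C$ outside $W$
bounds the conditional mean of $e^{\beta m_2}$ by that of
\[
\prod_Cg(|C\cap L_1|),\qquad\text{where } g(a)=1+(e^{\beta a}-1)/q .
\]
We have $g\ge1$ and $g(a+a')\ge g(a)g(a')$, so this product increases when edges are opened.
By monotonicity, its conditional mean is at most its mean in the whole free cylinder, which is
$Z^\one/Z^\emptyset$. Now use $\mathcal F\subseteq\mathcal H_{0.8}$,
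$Z^\circ\mu^\circ(\mathcal H_{0.8})=Z^\one\E^\one[e^{-\beta m_1};\mathcal H_{0.8}]$ and
$Z^{\tau^*}\ge Z^\emptyset$ in~\eqref{eq:dry1}. We get
\begin{equation}\label{eq:dry2}
\mu^{\tau^*}(\mathcal H_{0.9})\le2\,(Z^\one/Z^\emptyset)^2\;
\E^\one[e^{-\beta m_1};\mathcal H_{0.8}].
\end{equation}

On $\mathcal H_{0.8}$, at most $\rho N/5$ of the $\rho N$ cells of side $\ell_0$ have no vertex
of color~1 in layer~1. If that layer has fewer than $k=\lceil\rho N/4\rceil$ mixed plaquettes,
then at least half of the cells are entirely of color~1 there, and so $m_1\ge\rho N/2$. By
Lemma~\ref{lem:peierls}, the probability of $k$ or more mixed plaquettes is at most
$\binom Nke^{-bk}\le e^{-b\rho N/8}$ if $\beta_0$ is large. The expectation
in~\eqref{eq:dry2} is therefore at most $2e^{-b\rho N/8}$. Lemma~\ref{lem:gain} with
$\varepsilon=2^{-d}\rho/32$ now bounds~\eqref{eq:dry2} by $4e^{-b\rho N/16}$.
\end{proof}

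\section{Mixing time lower bound}\label{sec:lower}

In this section we prove Theorem~\ref{thm:main}. Fix $q\ge q_0$ and
$\beta\in(\beta_*,\beta_c)$.

Let $\Sigma$ consist of the top layer of the cylinder and all vertices with some horizontal
coordinate equal to $0$. The complement of $\Sigma$ is $\Lambda_{n-1}$. Conditioning $\mu^\tau$
on a coloring $\zeta$ of $\Sigma$ therefore gives the Potts measure on $\Lambda_{n-1}$ with a
boundary condition.

Although $\Sigma$ has order $n^{d-1}$ vertices, only order $n^{d-2}$ of them feel the state of
layer~1. The following lemma makes this precise.

\begin{lem}\label{lem:sides}
There is a $K_0=K_0(d,q,\beta)$ such that the following holds for every floor $\tau$. If
$\mathcal A$ depends only on layer~1, $\mathcal B$ depends only on $\Sigma$, and
$\mu^\tau(\mathcal B\mid\mathcal A)\ge1/4$, then $\mu^\tau(\mathcal B)\ge\exp(-K_0n^{d-2})$.
\end{lem}

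\begin{proof}
Sample layer~1 of $\sigma\sim\mu^\tau(\cdot\mid\mathcal A)$ and of $\sigma'\sim\mu^\tau$, and
couple the remaining colors by Lemma~\ref{lem:coupling}, with $F$ equal to layer~1. By
monotonicity and Fact~\ref{fact:decay}, a vertex at height $j$ lies in $W$ with probability at
most $Ce^{-cj}$, where $c,C$ depend on $d,q,\beta$.

For $U\subseteq\Sigma$, let $\|U\|$ be the sum of the heights of its vertices. Below the top,
$\Sigma$ has at most $dn^{d-2}$ vertices in each layer. Hence
$\E\|W\cap\Sigma\|\le K_1n^{d-2}$ for some $K_1=K_1(d,q,\beta)$. Let $s=8K_1n^{d-2}$, and let
$\mathcal B^+$ be the set of colorings of $\Sigma$ that differ from a member of $\mathcal B$ on
a set $U$ with $\|U\|\le s$. With probability at least $1/4-1/8$, we have both
$\sigma\in\mathcal B$ and $\|W\cap\Sigma\|\le s$. So $\mu^\tau(\mathcal B^+)\ge1/8$.

Recoloring one vertex changes the probability of a coloring of $\Sigma$ by a factor of at most
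$e^{2d\beta}$. Put $a=qe^{2d\beta}$. Since $|U|\le\|U\|$,
\[
\frac{\mu^\tau(\mathcal B^+)}{\mu^\tau(\mathcal B)}\le\sum_{\|U\|\le s}a^{|U|}
\le(ea)^s\sum_{U\subseteq\Sigma}e^{-\|U\|}
\le(ea)^s\exp\Big(\sum_{x\in\Sigma}e^{-\|\{x\}\|}\Big)=\exp(O(n^{d-2})).
\qedhere
\]
\end{proof}

Set $K=K_0+1$ and $t=\exp(-Kn^{d-2})$. Fix a power of two $J\ge\max\{2,2K/c_0\}$, with $c_0$
from Lemma~\ref{lem:gap}, and let $\ell=n/J=2^j$. There are $J^{d-1}$ cells of side $\ell$.
Define the events
\[
\mathcal A=\{\text{all $\ell$-cells are low}\},\qquad
\mathcal H=\{\text{some $\ell$-cell is high}\},\qquad
\mathcal M=(\mathcal A\cup\mathcal H)^c .
\]
We tune the floor so that $\mathcal A$ is unlikely, but only at the scale $n^{d-2}$.

\begin{lem}\label{lem:tune}
For large $n$ there is a $j$-graded floor $\tau$ with
$\,t\exp(-2\beta J^{d-1})\le\mu^\tau(\mathcal A)<t$.
\end{lem}

\begin{proof}
On $\mathcal A$, layer~1 has density at most $0.1$. So $\mu^\one(\mathcal A)<t$ for large $n$,
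by Lemma~\ref{lem:wet}.

Next consider $\tau^*$. If all cells are high, then layer~1 has density at least $0.9$, so
$\zz_\ell(\text{high})\to0$ by Lemma~\ref{lem:dry}. Also
$\zz_\ell(\text{intermediate})\to0$ by Lemma~\ref{lem:gap}(ii). The number of cells is fixed,
so Fact~\ref{fact:chess} gives $\mu^{\tau^*}(\mathcal A)\to1$.

For a floor $\tau$ and a set $O$ of sites, let $\tau[O]$ be $\tau$ with $O$ recolored to~2.
For $i=i_0,\dots,j$ we construct an $i$-graded floor $\tau_i$ and a $\Gamma_{2^i}$-orbit
$O^{(i)}\subseteq O_0$ such that
\begin{equation}\label{eq:bracket}
\mu^{\tau_i}(\mathcal A)<t\le\mu^{\tau_i[O^{(i)}]}(\mathcal A).
\end{equation}
We start with $\tau_{i_0}=\one$ and $O^{(i_0)}=O_0$. The points of $O_0$ lie in the interiors
of the $2^i$-cells, so $O^{(i)}$ has exactly one point in each. It therefore splits into
$2^{d-1}$ orbits of $\Gamma_{2^{i+1}}$, each of size $|\Gamma_{2^{i+1}}|$. Starting from
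$\tau_i$, recolor these orbits one at a time. By~\eqref{eq:bracket}, there is a first step
after which the probability of $\mathcal A$ is at least $t$. Let $\tau_{i+1}$ be the floor just
before this step, and let $O^{(i+1)}$ be the orbit recolored in it. Then $\tau_{i+1}$ is
$(i+1)$-graded and~\eqref{eq:bracket} is preserved.

Finally, $|O^{(j)}|=J^{d-1}$, so the two probabilities in~\eqref{eq:bracket} differ by a factor
of at most $\exp(2\beta J^{d-1})$ when $i=j$. Take $\tau=\tau_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\tau$ be the floor from Lemma~\ref{lem:tune} and write $\mu=\mu^\tau$. We first find a
bottleneck on the cylinder. Let $z=\zz_\ell(\text{low})$ and
$z'=\zz_\ell(\text{intermediate})$. By definition $z^{J^{d-1}}=\mu(\mathcal A)$, so
\[
z\ge\exp\big(-(K/J)\ell^{d-2}-2\beta\big).
\]
Lemma~\ref{lem:gap}(ii) and the choice of $J$ give
$z'/z\le\exp(2\beta-c_0\ell^{d-2}/2)$. On $\mathcal M$ every cell is low or intermediate, and
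at least one is intermediate. Summing Fact~\ref{fact:chess} over these possibilities, we obtain
\begin{equation}\label{eq:bottleneck}
\frac{\mu(\mathcal M)}{\mu(\mathcal A)}
\le\frac{(z+z')^{J^{d-1}}-z^{J^{d-1}}}{z^{J^{d-1}}}\le\exp(-\Omega(n^{d-2})).
\end{equation}

Now draw the coloring $\zeta$ of $\Sigma$ from $\mu(\cdot\mid\mathcal A)$, and let
$\pi=\mu(\cdot\mid\zeta)$. Each of the following fails with probability at most $1/4$:
\begin{enumerate}[(a)]
\item $\pi(\mathcal A)\le1/2$;
\item $\pi(\mathcal M)/\pi(\mathcal A)\le4\mu(\mathcal M)/\mu(\mathcal A)$;
\item $\pi(\mathcal A)\ge\mu(\mathcal A)/4$.
\end{enumerate}
For (a), the set $\mathcal B$ of $\zeta$ with $\mu(\mathcal A\mid\zeta)>1/2$ satisfies
$\mu(\mathcal B)\le2\mu(\mathcal A)<\exp(-K_0n^{d-2})$. So
$\mu(\mathcal B\mid\mathcal A)<1/4$ by Lemma~\ref{lem:sides}. For (b) and (c), note that the
law of $\zeta$ has density $\pi(\mathcal A)/\mu(\mathcal A)$ with respect to its law under
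$\mu$. This gives (c) directly. It also shows that the left side of (b) has mean at most
$\mu(\mathcal M)/\mu(\mathcal A)$, so (b) follows from Markov's inequality.

Fix a $\zeta$ that satisfies (a), (b) and (c). Together with $\tau$, it is our boundary
condition on $\Lambda_{n-1}$.

A Glauber step cannot turn a low cell into a high one, so
$Q(\mathcal A,\mathcal A^c)\le\pi(\mathcal M)$. The lower bound for the Glauber dynamics follows
from~\eqref{eq:conductance}, \eqref{eq:bottleneck}, (a) and (b).

For the Swendsen--Wang dynamics, reversibility gives
$Q(\mathcal A,\mathcal A^c)\le\pi(\mathcal M)+Q(\mathcal H,\mathcal A)$. In a high cell, at
least $90\%$ of the vertices of layer~1 have color~1 and lie above a floor site of color~1.
Each of them either belongs to $\Sigma$, or opens its floor edge independently with probability
$p\ge1/2$ and so keeps its color. The cell therefore becomes low in one step with probability
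$\exp(-\Omega(n^{d-1}))$, and the same bound holds for $Q(\mathcal H,\mathcal A)$. By (c),
$\pi(\mathcal A)\ge\exp(-O(n^{d-2}))$. Hence
$Q(\mathcal A,\mathcal A^c)/\pi(\mathcal A)\le\exp(-\Omega(n^{d-2}))$ for this chain as well.
\end{proof}

\section{Side-homogeneous boundary conditions}\label{sec:side}

Here we show that the minimal and maximal states above a wired floor differ at $\beta_*$.

\begin{proof}[Proof of Theorem~\ref{thm:side}]
Let $\beta>\beta_*$. By Lemma~\ref{lem:wet} and Lemma~\ref{lem:gap}(i), layer~1 has density at
least $0.9$ with $\mu^\one$-probability tending to~$1$. By translation invariance, each floor
edge of the cylinder is then open with probability at least $0.9p-o(1)$. For every fixed box
$B$ and large $n$, monotonicity bounds this probability above by
$\nu_B^1(e\text{ is open})$. Hence $\theta^1(\beta)\ge0.9p\ge5/6$, if $\beta_0$ is large.

Upper semicontinuity gives $\theta^1(\beta_*)\ge5/6$, and we saw in Section~\ref{sec:wet} that
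$\theta^0(\beta_*)\le1/2$. So at $\beta_*$, for every box $B$ and each of its floor edges $e$,
\[
\nu_B^1(e\text{ is open})-\nu_B^0(e\text{ is open})\ge\theta^1(\beta_*)-\theta^0(\beta_*)\ge1/3.
\qedhere
\]
\end{proof}

\section{Mixing time upper bound}\label{sec:upper}

We conclude by showing that weak spatial mixing rules out any larger bottleneck.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For a region $R$, let $\gamma(R)$ be the least constant such that
$\Var f\le\gamma(R)\sum_{x\in R}\E[\Var_xf]$ for all $f$ and all boundary conditions. Here
$\Var_U$ is the variance given the colors outside $U$. Since
$\taumix\le n^{O(1)}\gamma(\Lambda_n)$, it suffices to bound $\gamma(\Lambda_n)$.

Let $r=\lceil C\log n\rceil$. For a cube $R$ of side at most $n$, let $R'$ and $R''$ be the
cubes, possibly empty, obtained by removing its outer $r$ and $2r$ shells. If $C$ is large,
Lemma~\ref{lem:coupling} and Fact~\ref{fact:decay} show that the colors on $R\setminus R'$
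affect the law on $R''$ by at most $n^{-2}$ in total variation. Let $\Pi_1$ and $\Pi_2$ be the
conditional expectations given the colors on these two sets, acting on functions of mean zero.
The chain that alternates between them contracts total variation by $n^{-2}$, so
$\|\Pi_1\Pi_2\|^2\le n^{-2}$ and $\|\Pi_1+\Pi_2\|\le1+1/n$. It follows that
\[
(1-1/n)\Var f\le\E[\Var_{R'}f]+\E[\Var_{R\setminus R''}f],
\]
and so $(1-1/n)\gamma(R)\le\gamma(R')+\gamma(R\setminus R'')$.

The set $R\setminus R''$ is a union of $2d$ slabs of thickness at most $2r$. Order its vertices
slab by slab, sweeping each slab along a long direction. Every initial segment of this order is
joined to the rest of the set by $O(rn^{d-2})$ edges. The canonical paths bound in terms of
cut-width (see~\cite{BKMP,Mar}) gives $\gamma(R\setminus R'')\le\exp(O(rn^{d-2}))$. Iterating
the recursion at most $n$ times proves the theorem.
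\end{proof}

\end{document}
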